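\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\epsilon}
\newcommand{\G}{\Gamma}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}\ }
\DeclareMathOperator{\DL}{DL}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\ent}{ent}
\DeclareMathOperator{\cov}{cov}

\begin{document}
\title{Spaces of higher rank not quasi-isometric to Cayley graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Eskin, Fisher and Whyte showed that the non-unimodular groups $\Sol(m,n)$ and the graphs $\DL(m,n)$, $m\ne n$, are not quasi-isometric to finitely generated groups. We extend both results to every rank. In particular we answer two questions of Bartholdi, Neuhauser and Woess on horocyclic products of trees, and we classify the nondegenerate diagonal groups $\R^k\ltimes\R^m$ up to quasi-isometry.

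In the absence of rank one factors, rigidity holds even for quasi-isometric embeddings and for bilipschitz embeddings of asymptotic cones. Its proof rests on a convexity argument and uses no volume estimates.
\end{abstract}

\section{Introduction and statement of results}

A map $\phi:X\to X'$ of metric spaces is a \emph{$(\kappa,C)$-quasi-isometric embedding} if
\[
\kappa^{-1}d(x,y)-C\le d(\phi x,\phi y)\le\kappa\, d(x,y)+C
\]
for all $x,y$. It is a \emph{quasi-isometry} if moreover its image is $C$-dense. Allowing $C$ to grow sublinearly in the distance to a base point gives Cornulier's weaker notion of \emph{sublinear bilipschitz equivalence} \cite{Co1}.

Woess asked whether every connected, locally finite, vertex-transitive graph is quasi-isometric to a Cayley graph. Eskin, Fisher and Whyte \cite{EFW1} proved that the Diestel--Leader graphs $\DL(m,n)$ with $m\neq n$ are not, and obtained the same conclusion for the Lie groups $\Sol(m,n)$. These spaces have rank one, in the sense that their height function takes values in $\R$. This paper treats heights with values in $\R^k$.

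We begin with Lie groups. Let $G=\R^k\ltimes_\psi\R^m$. The eigenvalues of $\psi(a)$ have moduli $e^{\lambda_1(a)},\dots,e^{\lambda_m(a)}$ for linear forms $\lambda_l$, the \emph{weights}, and $G$ is unimodular exactly when $\sum\lambda_l=0$. Call $G$ \emph{nondegenerate} if the weights are nonzero and span $(\R^k)^*$. Call it \emph{diagonal} if $\psi(a)$ is the diagonal matrix with entries $e^{\lambda_l(a)}$.

\begin{theorem}\label{t:lie}
Let $G$ be nondegenerate and diagonal. If $G$ is quasi-isometric to a finitely generated group, then $G$ is a direct product of groups each of which is either unimodular or of the form $\R\ltimes\R^n$ with $\R$ acting by homotheties.
\end{theorem}

Factors of the second kind are real hyperbolic spaces, so they cannot be excluded. The case $k=1$, $m=2$ contains the theorem of \cite{EFW1} on $\Sol(m,n)$.

Say that $G$ has \emph{no rank one factor} if, for every line in $(\R^k)^*$, the weights outside that line span $(\R^k)^*$. This is the generic situation when $m>k\ge2$. Here we can drop diagonalizability and prove more.

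\begin{theorem}\label{t:sbe}
Let $G=\R^k\ltimes\R^m$ be nondegenerate and not unimodular, with no rank one factor. Then $G$ is not sublinearly bilipschitz equivalent to any unimodular compactly generated locally compact group.
\end{theorem}

The next result confirms, for this class of groups, Cornulier's conjecture that quasi-isometric completely solvable Lie groups are isomorphic \cite[Conjecture 19.113]{Co2}.

\begin{theorem}\label{t:lieclass}
Two nondegenerate diagonal groups are quasi-isometric if and only if they are isomorphic.
\end{theorem}

We turn to graphs. Let $N\ge2$ and $q_1,\dots,q_N\ge2$. Give the regular tree of valence $q_i+1$ an integer height $h$ such that each vertex has one neighbor above it and $q_i$ below. The vertices of $\DL(q_1,\dots,q_N)$ are the tuples of vertices $(x_1,\dots,x_N)$ with $\sum h(x_i)=0$. An edge moves one coordinate a step up and another a step down. These vertex-transitive graphs were studied by Bartholdi, Neuhauser and Woess. The following two theorems answer their questions \cite[Remark 3.22(c),(b)]{BNW}.

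\begin{theorem}\label{t:dl}
The graph $\DL(q_1,\dots,q_N)$ is quasi-isometric to a finitely generated group if and only if $q_1=\dots=q_N$. If $N\ge3$ and the $q_i$ are not all equal, it is not sublinearly bilipschitz equivalent to any unimodular compactly generated locally compact group.
\end{theorem}

\begin{theorem}\label{t:dlclass}
The graphs $\DL(q_1,\dots,q_N)$ and $\DL(q'_1,\dots,q'_{N'})$ are quasi-isometric if and only if $N=N'$ and, after reordering, there are positive integers $r,s$ with $q_i^r=(q_i')^s$ for all $i$.
\end{theorem}

The graph $\DL(q_1,\dots,q_N)$ is the $1$-skeleton of an $(N-2)$-connected cocompact complex \cite{BNW}. Woess's question therefore still has a negative answer if one demands any fixed degree of large scale connectivity.

\head{Earlier work.} In rank one, Ferragut \cite{Fe} extended the rigidity theorem of \cite{EFW1} to horospherical products of two hyperbolic spaces with different growth exponents. Deng and Ni \cite{DN} recently deduced that the homogeneous ones are not quasi-isometric to unimodular groups. The negatively curved groups $\R\ltimes\R^m$ are treated in \cite{SX,Xie}. We use the rank one theory as an input, only for rank one factors and for $N=2$, and we do not reprove it.

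In higher rank, Peng \cite{Pe} described the quasi-isometries of unimodular nondegenerate groups, which gives the unimodular case of Theorem~\ref{t:lieclass}. Dymarz, Peng and Taback \cite{DPT} treated the graphs with equal $q_i$. Quasi-isometric rigidity of the class of virtually polycyclic groups, also a statement about unimodular groups, is the subject of the recent preprint \cite{OA}. For irreducible non-unimodular groups of higher rank, the closest result we know is that of Bourdon and R\'emy \cite{BR}. They use $L^p$-cohomology to find a continuum of quasi-isometry classes in a family of five-dimensional groups of rank two.

\section{Quasi-isometric embeddings are height respecting}

All our examples fit into one class of spaces. A \emph{boundary} is a nonempty complete metric space $(Z,\rho)$ for which there is $\Lambda>1$ such that every annulus $\{z':r\le\rho(z,z')\le\Lambda r\}$, $r>0$, is nonempty. Following Bonk and Schramm \cite{BS}, we metrize $Y=Z\times\R$ as follows. For $x=(z,t)$ and $y=(z',t')$ put $h(x)=t$ and
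\begin{equation}\label{e:metric}
\mu(x,y)=\log\big(\rho(z,z')+e^{\max(t,t')}\big),\qquad d(x,y)=2\mu(x,y)-h(x)-h(y).
\end{equation}

\begin{definition}[Model space]
Let $A$ be a Euclidean space of dimension $k$. Let $\alpha_1,\dots,\alpha_N$ be nonzero linear forms that span $A^*$, none a positive multiple of another. We call these \emph{weights} as well. Let $Z_1,\dots,Z_N$ be boundaries and $Y_i=Z_i\times\R$. The \emph{model space} is $X=A\times Z_1\times\dots\times Z_N$, with
\[
h(a,z)=a,\qquad \pi_i(a,z)=(z_i,\alpha_i(a))\in Y_i,\qquad d(x,y)=\sum_i d(\pi_ix,\pi_iy).
\]
\end{definition}

A line in $A^*$ is \emph{split} if the weights outside it do not span $A^*$. An index $i$ is \emph{rigid} if $\alpha_i$ lies on no split line. The space $A^*$ is the direct sum of the split lines and the span of the rigid weights. Accordingly
\begin{equation}\label{e:split}
X=X_0\times X_1\times\dots\times X_p,
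\end{equation}
where $X_1,\dots,X_p$ are model spaces with $k=1$, the \emph{rank one factors}, and $X_0$ is a point or a model space with no split line. If $i$ is rigid, we can write
\begin{equation}\label{e:circuit}
\alpha_i=\sum_{l\in I}\theta_l\alpha_l,\qquad |I|\ge2,\quad\theta_l\neq0,\quad(\alpha_l)_{l\in I}\text{ linearly independent}.
\end{equation}
The indices $l\in I$ are then rigid, and no such $\alpha_l$ is parallel to $\alpha_i$.

Data of a second model space $X'$ carry primes. When a $(\kappa,C)$-quasi-isometric embedding is under discussion, implied constants in $O(\cdot)$ and $\asymp$ depend only on $\kappa$, $C$, $X$ and $X'$.

\begin{definition}[Standard map]
A map $X\to X'$ is \emph{standard} if, after renumbering the weights of $X'$, it has the form
\[
(a,z)\mapsto(La+b,f_1(z_1),\dots,f_N(z_N)),
\]
where $L$ is a linear isomorphism with $\alpha'_i\circ L=c_i\alpha_i$, $c_i>0$, and
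$\rho(f_iz,f_iz')\asymp e^{\alpha'_i(b)}\rho(z,z')^{c_i}$.
\end{definition}

\begin{theorem}\label{t:main}
Suppose that $X$ has no rank one factor, $k'\le k$ and $N'\le N$. Then $k'=k$ and $N'=N$ whenever a $(\kappa,C)$-quasi-isometric embedding $\phi:X\to X'$ exists, and every such $\phi$ is within distance $O(1)$ of a standard map. If $\phi$ is a quasi-isometry, the maps $f_i$ are bijections.
\end{theorem}

The theorem applies in particular to all quasi-isometric embeddings of $X$ into itself. It assumes no homogeneity and no bound on growth. Rank one factors can always be separated off:

\begin{theorem}\label{t:prod}
Let $\phi:X\to X'$ be a $(\kappa,C)$-quasi-isometry of model spaces. Then $k=k'$, $N=N'$ and $p=p'$. After renumbering the rank one factors of $X'$, for every $\eps>0$ and $0\le e\le p$ the coordinates in \eqref{e:split} satisfy
\[
\kappa^{-1}d(x_e,y_e)-\eps\,d(x,y)-C_\eps\le d(\phi(x)_e,\phi(y)_e)\le\kappa\, d(x_e,y_e)+\eps\,d(x,y)+C_\eps,
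\]
with $C_\eps$ depending only on $\eps,\kappa,C,X,X'$. Freezing the other coordinates gives quasi-isometries $X_e\to X'_e$ with constants $O(1)$.
\end{theorem}

\head{Outline of the proof.} Like \cite{EFW1}, we differentiate the height of the image in a generic position and afterwards remove the genericity. The steps are carried out differently, and in an asymptotic cone. In Step~I a Ramsey argument replaces the map by Lipschitz functions on $A$ with a separation property. In Step~II we show that this property forces components of sublevel sets to be convex, and then that they have no corners. This replaces the volume comparison that excludes flips in \cite{EFW1}. Step~III passes from generic flats to all flats, and then back to $X$.

\section{Geometry of the model spaces}

\subsection{The examples}\label{s:ex}

A boundary is \emph{regular of dimension $\delta$} if, for $r\le R$, the least number of sets of diameter at most $r$ covering a ball of radius $R$ is comparable to $(R/r)^\delta$. A model space whose boundaries are regular of dimensions $\delta_i$ is called \emph{regular}. It is \emph{balanced} if $\sum\delta_i\alpha_i=0$.

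\head{Graphs.} Take $A=\{a\in\R^N:\sum a_i=0\}$ and $\alpha_i(a)=a_i$. Let $Z_i$ be the set of lower ends of the $i$th tree, with $\log\rho$ the height at which the two vertical lines merge. The natural map from $Y_i$ to the tree changes distances by at most $2\log2$.

Distance in $\DL(q_1,\dots,q_N)$ is comparable to the sum of the tree distances. Indeed, one can first correct the heights, and then correct each coordinate in turn while another coordinate goes down and comes back. So the graph is quasi-isometric to $X$. Here $\delta_i=\log q_i$, and $X$ is balanced exactly when the $q_i$ are equal. There is no rank one factor if $N\ge3$.

\head{Lie groups.} Let $G=\R^k\ltimes_\psi\R^m$ be nondegenerate. Each generalized weight space is contracted by some $\psi(a)$, and $\|\psi(a)\|$ grows at most exponentially. Hence, up to multiplicative and additive constants, the distance between $xa$ and $x'a'$ is
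\begin{equation}\label{e:lie}
|a-a'|+\log\big(1+\|\psi(-a)(x-x')\|\big).
\end{equation}
Suppose $G$ is diagonal. On each ray containing a weight choose $\alpha_i$ so that the weights on this ray are $\lambda_l=\nu_l\alpha_i$ with $\nu_l\ge1$. Let $Z_i$ be the corresponding coordinate subspace with the metric $\max_l|x_l-x'_l|^{1/\nu_l}$. By \eqref{e:metric} and \eqref{e:lie}, $G$ is quasi-isometric to $X$. Here $\delta_i=\sum\nu_l$, so $X$ is balanced exactly when $G$ is unimodular. The splitting \eqref{e:split} comes from a direct product $G=G_0\times\dots\times G_p$.

A general $\psi$ is the product of the diagonal action with the same weights and a commuting action of polynomial growth. By \eqref{e:lie}, $G$ is then sublinearly bilipschitz equivalent to the diagonal group. This is a case of a theorem of Cornulier \cite{Co1}.

\subsection{Asymptotic cones}

Fix a nonprincipal ultrafilter $\omega$, scales $R_n\to\infty$ and base points in $X$, and measure heights from the base points. Let $T_i$ be the resulting asymptotic cone of $Y_i$. The functions $h$ and $\mu$ pass to $T_i$, where
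\[
d(x,y)=2\mu(x,y)-h(x)-h(y),\qquad \mu(x,z)\le\max(\mu(x,y),\mu(y,z)).
\]
Subdividing finely and using the second formula gives
\begin{equation}\label{e:path}
\mu(x,y)\le\max h\circ\gamma\quad\text{for every path $\gamma$ from $x$ to $y$ in $T_i$}.
\end{equation}
In particular, a path of constant height is constant.

A \emph{line} $\xi:\R\to T_i$ is a limit of lines $\{z_n\}\times\R$, parametrized by height. Every point lies on a line. By \eqref{e:metric}, two distinct lines agree exactly on some interval $[t,\infty)$, and we say that they \emph{part} at $t$.

Through each point $x=[(z_n,t_n)]$ pass infinitely many lines which pairwise part at $h(x)$. To get the $l$th one, choose a point whose distance from $z_n$ lies between $r$ and $\Lambda r$, where $r=(2\Lambda)^{-l}e^{t_n}$.

The cone of $X$ is
\[
X_\omega=\{(a,x_1,\dots,x_N)\in A\times T_1\times\dots\times T_N: h(x_i)=\alpha_i(a)\},
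\]
with the sum of the metrics of the $T_i$. A tuple of lines defines a \emph{flat} $\xi:A\to X_\omega$, whose $i$th coordinate is $\xi_i(\alpha_i(a))$. Flats are uniformly Lipschitz and cover $X_\omega$. Two flats that differ in only one line agree on a half-space.

\begin{theorem}\label{t:cone}
Let $X,X'$ be as in Theorem~\ref{t:main}, and let $F:X_\omega\to X'_\omega$ be a $\kappa$-bilipschitz embedding. Then $k'=k$, $N'=N$, and after renumbering
\[
F(a,x_1,\dots,x_N)=(La+b,f_1(x_1),\dots,f_N(x_N)).
\]
Here $\alpha'_i\circ L=c_i\alpha_i$ with $c_i\in[\kappa^{-1},\kappa]$, and $f_i$ multiplies distances by $c_i$.
\end{theorem}

\section{Step I}

In this section $X$ and $X'$ are arbitrary model spaces and $F:X_\omega\to X'_\omega$ is a $\kappa$-bilipschitz embedding. Write $F_j$ for its coordinate in $T'_j$, and put $u=h\circ F$ and $u_j=\alpha'_j\circ u$. Fix a flat $\xi$.

For $s\in\R^N$ we shall construct a function $U(\,\cdot\,;s)$. It should be thought of as $u$ on a generic flat whose $i$th line agrees with $\xi_i$ above height $s_i$.

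A \emph{switch} replaces a pair $(a,s)\in A\times\R^N$ by a pair $(a,s')$ such that $\alpha_i(a)\ge\max(s_i,s'_i)$ whenever $s_i\ne s'_i$. An \emph{admissible path} is a finite concatenation of switches and of continuous paths in $A$ along which $s$ is fixed.

\begin{proposition}\label{p:U}
There are $K,c>0$ and a map $U:A\times\R^N\to A'$ with the following properties, where $U_j=\alpha'_j\circ U$.
\begin{itemize}
\item[\rm(U1)] Each $U(\,\cdot\,;s)$ is $K$-Lipschitz, and $U$ is unchanged by switches.
\item[\rm(U2)] $|U(a;s)-u(\xi(a))|\le K\sum_i(s_i-\alpha_i(a))^+$.
\item[\rm(U3)] Given $a,s,i$ and $0<r<s_i-\alpha_i(a)$, there is $j$ such that
\[
\max U_j\ge U_j(a;s)+cr
\]
on every admissible path that starts at $(a,s)$ and reaches $\{\alpha_i=\alpha_i(a)+r\}$.
\end{itemize}
\end{proposition}

Given heights $t_1>\dots>t_l$, an \emph{$M$-family} is a set of lines indexed by the words in $\{1,\dots,M\}^l$, such that two lines part at $t_j$ when their words first differ in position $j$. Since every point branches infinitely, there are $M$-families through any point of height at least $t_1$. We need a standard Ramsey lemma.

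\begin{lemma}\label{l:ramsey}
Fix $N$ lists of heights, a number $n$ of colors, and $M'$. For large $M$, every $n$-coloring of a product of $N$ $M$-families is constant on a product of $M'$-subfamilies.
\end{lemma}

\begin{proof}
For $N=1$ take $M=nM'$, and use the pigeonhole principle and induction on the length of the words. In general, let $M_1$ work for the first $N-1$ factors, and shrink these to $M_1$-families. Color each line of the last family by the coloring it induces on their product. Apply the case $N=1$, and then the inductive hypothesis.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:U}]
Fix a finite set $D\subset\R$ and $\eps>0$. For each $i$ and $t\in D$ choose an $M$-family $\mathcal L_i(t)$ of lines through $\xi_i(t)$, whose list of heights is $D\cap(-\infty,t)$. For $s\in D^N$, every flat $\eta\in\prod_i\mathcal L_i(s_i)$ satisfies
\[
d(\eta(a),\xi(a))\le2\sum_i(s_i-\alpha_i(a))^+.
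\]
So on the ball $|a|\le1/\eps$ the functions $u\circ\eta$ lie in a compact set of functions that does not depend on $M$. Partition that set into finitely many pieces of diameter at most $\eps$, and color $\eta$ by the piece containing $u\circ\eta$.

Take $M$ large and apply Lemma~\ref{l:ramsey} once for each $s\in D^N$. We may then assume that the $\mathcal L_i(t)$ are $2$-families and that each product $\prod_i\mathcal L_i(s_i)$ has a single color. Select one line from each $\mathcal L_i(t)$. Let $\eta^s$ be the flat formed by the lines selected from the $\mathcal L_i(s_i)$, and put $U^{D,\eps}(a;s)=u(\eta^s(a))$. This function satisfies (U1) and (U2) for $s\in D^N$, with a uniform $K$.

Let $a,s,i,r$ be as in (U3), with $s\in D^N$, $|a|\le1/\eps$ and $t=\alpha_i(a)+r\in D$. Choose two lines of $\mathcal L_i(s_i)$ that part at $t$. Substituting them for the $i$th line of $\eta^s$ and evaluating at $a$ gives points $x,y$ with $d(x,y)=2r$. For some $j$ we have $d(F_jx,F_jy)\ge2cr$, where $c=1/(\kappa N')$. Both $u(x)$ and $u(y)$ are within $\eps$ of $U^{D,\eps}(a;s)$, so
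\[
\mu(F_jx,F_jy)\ge U_j^{D,\eps}(a;s)+cr-|\alpha'_j|\eps .
\]

Consider an admissible path from $(a,s)$ that lies in $\{|\cdot|\le1/\eps\}\times D^N$, stopped when $\alpha_i$ first equals $t$. Since $t<s_i$, no switch changes $s_i$. Lift the path to $X_\omega$ twice, using the selected lines in the coordinates other than $i$, and one of our two lines in coordinate $i$. The lifts are continuous at switches, because there the lines being exchanged agree with those of $\xi$. They start at $x$ and $y$ and end at the same point. Along both, $u$ is within $\eps$ of $U^{D,\eps}$. By \eqref{e:path}, the path satisfies
\[
\max U_j^{D,\eps}\ge U_j^{D,\eps}(a;s)+cr-2|\alpha'_j|\eps .
\]
The index $j$ does not depend on the path.

Let $U$ be the pointwise limit of $U^{D,\eps}$ along an ultrafilter on the pairs $(D,\eps)$ for which $\eps\to0$ and each real number almost surely belongs to $D$. For fixed $s$ the convergence is uniform on compact sets. For fixed $a,s,i,r$ the ultrafilter selects one index $j$, and any given admissible path is almost surely among those considered above. This proves (U1)--(U3).
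\end{proof}

\section{Step II}

This section takes place in the Euclidean space $A$. Let $\Omega\subset A$ be nonempty, open and convex.

\begin{definition}
A Lipschitz map $w=(w_1,\dots,w_{N'}):\Omega\to\R^{N'}$ is \emph{separating} if there is $c>0$ with the following property. For all $a\in\Omega$, $i\le N$ and $r>0$ there is $j$ such that $\max w_j\ge w_j(a)+cr$ on every path in $\Omega$ from $a$ to $\{\alpha_i=\alpha_i(a)+r\}$. We say that $j$ \emph{blocks} $(a,i,r)$.
\end{definition}

This condition is a one-sided relative of the Lipschitz light condition of Cheeger and Kleiner \cite{CK}. It passes to convex open subsets. It also passes to \emph{blow-ups}, that is, to locally uniform limits on $A$ of maps $v\mapsto(w(y+\eps_nv)-w(y))/\eps_n$ with $\eps_n\to0$. To see this, fix $(a,i,r)$ and pass to a subsequence along which the blocking index is constant.

Call a function \emph{ruled} if it has the form $g\circ\alpha_i$ for some $i$. Our goal is the following.

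\begin{theorem}\label{t:ruled}
If $w$ is separating and $N'=N$, then every $w_j$ is ruled.
\end{theorem}

\subsection{Convexity}

\begin{lemma}\label{l:diff}
Let $w$ be separating and differentiable at $a$. For each $i$ and all small $r$, if $j$ blocks $(a,i,r)$ then $dw_j(a)$ is a positive multiple of $\alpha_i$. Hence $N'\ge N$. If $N'=N$, then $j$ is determined by $a$ and $i$, and $i\mapsto j$ is a bijection.
\end{lemma}

\begin{proof}
Suppose $j$ blocks $(a,i,r)$ for arbitrarily small $r$. Testing on segments gives $dw_j(a)v\ge c$ whenever $\alpha_i(v)=1$. A linear form with this property is a positive multiple of $\alpha_i$. The rest follows because there are finitely many $j$, and the weights lie on distinct rays.
\end{proof}

Until the end of \S\ref{s:corners}, $w$ is separating and $N'=N$. Let $f$ be one of the $w_j$, and let $K$ be its Lipschitz constant. By Rademacher's theorem and Lemma~\ref{l:diff}, $df\ne0$ almost everywhere. By the coarea formula, preimages under $f$ of null sets are null.

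\begin{lemma}[Convexity]\label{l:convex}
Every component $V$ of $\{f<t\}$ equals
\[
P(V)=\Omega\cap\bigcap_i\{\alpha_i<\sup\nolimits_V\alpha_i\}.
\]
\end{lemma}

\begin{proof}
By the coarea formula, for almost every $t$ the map $w$ is differentiable at $\mathcal H^{k-1}$-almost every point of $\{f=t\}$. Consider such a $t$ first.

Let $a\in\partial V\cap\Omega$ be a point of differentiability. By Lemma~\ref{l:diff} there is $i$ such that the index of $f$ blocks $(a,i,r)$ for all small $r$. For each $r>0$, every point of $V$ can be reached from $a$ by a path on which $f<t+cr$. So $\sup_V\alpha_i\le\alpha_i(a)$, and $a\notin P(V)$.

Thus $\partial V\cap P(V)$ is $\mathcal H^{k-1}$-null. If the convex set $P(V)$ contained a ball disjoint from $\overline V$, then parallel segments from a ball in $V$ to that ball would all meet this null set, which is impossible. Hence $V\subset P(V)\subset\overline V$.

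For arbitrary $t$, write $V$ as an increasing union of components $V_n$ of $\{f<t_n\}$, where the $t_n<t$ are values of the above kind. Then $V_n\subset P(V_n)\subset\overline{V_n}\cap\Omega\subset V$, so $V=\bigcup P(V_n)=P(V)$.
\end{proof}

\subsection{There are no corners}\label{s:corners}

\begin{lemma}[Corners]\label{l:corner}
If $f$ is not ruled, then at some point it has a blow-up $\max_{i\in I}c_i\alpha_i$, with $|I|\ge2$ and all $c_i>0$.
\end{lemma}

\begin{proof}
Fix a countable dense set of base points in $\Omega$. For a base point $a_0$ and $t>f(a_0)$, let $V_t$ be the component of $\{f<t\}$ containing $a_0$, and put $b_i(t)=\sup_{V_t}\alpha_i$. The $b_i$ are nondecreasing. Hence almost every $t$ is \emph{good}, meaning that for all base points with $f(a_0)<t$ and all $i$, the function $b_i$ is either infinite near $t$, or finite near $t$ and differentiable at $t$.

\emph{Case 1. For some base point, some good $t$ and some $y\in\partial V_t\cap\Omega$, the set $I=\{i:\alpha_i(y)=b_i(t)\}$ has at least two elements.} For small $\eps$ the open ball $B(y,\eps)$ lies in $V_{t+K\eps}$, so $b_i'(t)>0$ for $i\in I$. Put $M(v)=\max_{i\in I}\alpha_i(v)/b'_i(t)$. Fix $v\in A$ and $\tau\in\R$. By Lemma~\ref{l:convex}, for small $\eps$ the point $y+\eps v$ lies in $V_{t+\eps\tau}$ if $M(v)<\tau$, and outside it if $M(v)>\tau$. In particular
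\[
\limsup_{\eps\downarrow0}\,(f(y+\eps v)-t)/\eps\le M(v).
\]
Let $v_0$ point from $y$ to a point of $V_t$, so that $M(v_0)<0$. Given $\theta>0$, choose $\tau$ with $M(v+\theta v_0)<\tau<M(v)$. The segment from $y+\eps(v+\theta v_0)$ to $y+\eps v$ meets $\partial V_{t+\eps\tau}$, where $f=t+\eps\tau$. So the lower limit is at least $M(v+\theta v_0)-K\theta|v_0|$. Letting $\theta\to0$ shows that the blow-up at $y$ is $M$.

\emph{Case 2. For all base points and good $t$, exactly one constraint is active at each point of $\partial V_t\cap\Omega$.} Then $\overline{V_t}$ meets the connected set $\Omega\cap\{\alpha_i=b_i(t)\}$ in a relatively open and closed subset. So $f=t$ on this whole hyperplane section as soon as $\overline{V_t}$ meets it.

Almost every $a$ has $f(a)$ good and $df(a)\neq0$, and so lies on the boundary of some $V_{f(a)}$. For such $a$, the function $f$ is therefore constant on $\Omega\cap(a+\ker df(a))$.

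Let $B\subset\Omega$ be a ball so small that any two nonparallel hyperplanes $a+\ker\alpha_i$ and $a'+\ker\alpha_l$ with $a,a'\in B$ meet in $\Omega$. Suppose $\ker df$ took two different values on subsets of $B$ of positive measure. Then $f$ would be almost everywhere equal to one constant on those subsets, which is impossible. So $\ker df$ is essentially constant on $B$, and hence on $\Omega$. Thus $f$ is ruled in Case 2.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:ruled}]
Among all counterexamples, on all domains, take one with the least number of coordinates that are not ruled. Say $w_1$ is not ruled. Blow up $w$ at the point given by Lemma~\ref{l:corner}; ruled coordinates remain ruled. Now restrict to a small ball $B$ centered at a generic point of a crease of $w_1$. On $B$ we have $w_1=\max(\beta,\beta')$ for two nonparallel linear forms, and the center of $B$ lies on $H=\ker\nu$, where $\nu=\beta-\beta'$.

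On each half-ball $B^\pm=B\cap\{\pm\nu>0\}$ the function $w_1$ is ruled. By minimality every $w_j$ is ruled on $B^+$ and on $B^-$. Let $J$ be the set of $j$ for which $w_j$ is nonconstant on $B\cap H$. Since $dw_j\ne0$ almost everywhere, $j\in J$ exactly when the weight ruling $w_j$ on $B^+$ is not parallel to $\nu$. The same holds for $B^-$. Note that $1\in J$.

For almost every $y\in B\cap H$, the functions of one variable that describe the $w_j|_{B^\pm}$, $j\in J$, are all differentiable at the values corresponding to $y$. Blow up at such a point. We get a separating map on $A$, still called $w$. For $j\in J$, the function $w_j$ equals a linear form $\beta_j^\pm$ on $\{\pm\nu\ge0\}$, and this form is a multiple of a weight not parallel to $\nu$. For $j\notin J$, it is a function of $\nu$. By Lemma~\ref{l:diff}, each of the lists $(\beta_j^+)_{j\in J}$ and $(\beta^-_j)_{j\in J}$ consists of exactly one positive multiple of every weight not parallel to $\nu$.

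Continuity gives $\beta_j^+-\beta_j^-=\theta_j\nu$, with $\theta_1=1$. Suppose some $\theta_j<0$. Then $w_j=\min(\beta_j^+,\beta_j^-)$. The two forms are independent, since they are distinct and have the same nonzero restriction to $H$. So $\{w_j<0\}$ is connected but not convex, contrary to Lemma~\ref{l:convex}. Hence all $\theta_j\ge0$.

Fix $v$ with $\nu(v)=1$. The quantity $\beta(v)/\|\beta|_H\|$ depends only on the ray of a form $\beta$. Its sums over the two lists are therefore equal. But their difference is $\sum_{j\in J}\theta_j/\|\beta_j^+|_H\|>0$, a contradiction.
\end{proof}

\subsection{Application to generic flats}

Put $\Delta_s=\{a:\alpha_i(a)<s_i\text{ for all }i\}$. If $\Delta_s\neq\emptyset$, then by (U3) the map $(U_j(\,\cdot\,;s))_j$ is separating on $\Delta_s$. Lemma~\ref{l:diff} gives $N'\ge N$. It also shows that the derivative of $U(\,\cdot\,;s)$ is injective wherever it exists, so $k'\ge k$.

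Thus $N'=N$ and $k'=k$ under the hypotheses of Theorem~\ref{t:cone}, and also whenever $F$ is bijective. \emph{We assume these two equalities from now on.} The derivative of $U(\,\cdot\,;s)$ is then an isomorphism that matches the weight rays of $X'$ with those of $X$. In particular it matches split lines with split lines.

\begin{corollary}\label{c:affine}
On $\Delta_s$ every $U_j(\,\cdot\,;s)$ is ruled. If $j$ is rigid, it is the restriction of an affine function $P_j^s$, whose linear part is a positive multiple of a rigid weight.
\end{corollary}

\begin{proof}
By Theorem~\ref{t:ruled} we can write $U_j(a;s)=g_j(\beta_j(a))$, with $\beta_j$ a weight. For rigid $j$, write $\alpha'_j=\sum_{l\in I}\theta_l\alpha'_l$ as in \eqref{e:circuit}. Almost everywhere,
\[
g_j'(\beta_j(a))\,\beta_j=\sum_{l\in I}\theta_l\,g'_l(\beta_l(a))\,\beta_l ,
\]
and all the derivatives are nonzero. The forms $\beta_l$, $l\in I$, are independent. So for fixed $l\in I$, the function $g'_j(\beta_j(a))$ is a constant multiple of $g'_l(\beta_l(a))$. Since $\beta_j$ and $\beta_l$ are independent, Fubini's theorem shows that $g'_j$ is locally essentially constant.
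\end{proof}

\begin{corollary}\label{c:support}
Suppose $U(\,\cdot\,;s)$ is differentiable at $a\in\Delta_s$ and $dU_j$ is there a positive multiple of $\alpha_i$. Then any admissible path from $(a,s)$ on which $U_j\le U_j(a;s)$ stays in $\{\alpha_i\le\alpha_i(a)\}$.
\end{corollary}

\begin{proof}
By Lemma~\ref{l:diff}, the index given by (U3) is $j$ for all small $r$.
\end{proof}

\section{Step III}

\subsection{From generic flats to all flats}

Let $S$ be the set of $s\in\R^N$ such that for every $l$ there is a point $y$ with
\begin{equation}\label{e:facet}
\alpha_l(y)=s_l,\qquad \alpha_i(y)<s_i\quad(i\ne l).
\end{equation}
This set is open and convex, and $\Delta_s\neq\emptyset$ for $s\in S$. Because the weights lie on distinct rays, $S$ contains $s(a,\eps)=(\alpha_i(a)+\eps|\alpha_i|)_i$ for all $a\in A$ and $\eps>0$. By (U2),
\begin{equation}\label{e:shrink}
u(\xi(a))=\lim_{\eps\to0}U(a;s(a,\eps)).
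\end{equation}

\head{Bridges.} Fix $s\in S$, an index $l$, a point $y$ as in \eqref{e:facet}, and $v$ with $\alpha_l(v)=1$. Let $s^\tau$ be $s$ with $s_l$ replaced by $s_l+\tau$. For small $|\tau|$ the point $y+\tau v$ satisfies \eqref{e:facet} for $s^\tau$. There is an admissible path from $(y,s)$ to $(y+\tau v,s^\tau)$: follow the segment, and switch at the end where $\alpha_l$ is larger. We call it the \emph{bridge}. Along it $U$ varies by at most $K|\tau||v|$.

\begin{lemma}\label{l:indep}
For rigid $j$, the function $P_j^s$ does not depend on $s\in S$, and it equals $u_j\circ\xi$.
\end{lemma}

\begin{proof}
Keep the notation above. Suppose first that the linear part of $P_j^s$ is a positive multiple of $\alpha_i$ with $i\ne l$. Since $\alpha_i(y)<s_i=\sup_{\Delta_s}\alpha_i$, there is an open ball $B$ with $\overline B\subset\Delta_s$ and $\inf_BP_j^s>P_j^s(y)$. Let $s'=s^\tau$, with $|\tau|$ so small that $B\subset\Delta_{s'}$ and $U_j<\inf_BP_j^s$ on the bridge.

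For $a,a'\in B$, join $(a,s)$ to $(a',s')$ by the segment from $a$ to $y$, the bridge, and the segment from $y+\tau v$ to $a'$. The function $U_j$ is affine on both segments. So on the whole path
\[
U_j\le\max\big(P_j^s(a),P_j^{s'}(a')\big).
\]
Suppose $P_j^{s'}<P_j^s$ somewhere in $B$. Then we can choose a point $a$ at which $U(\,\cdot\,;s)$ is differentiable, and $a'$ near $a$, with $P_j^{s'}(a')<P_j^s(a)$ and $\alpha_i(a')>\alpha_i(a)$. This contradicts Corollary~\ref{c:support}. If $P_j^{s'}>P_j^s$ somewhere in $B$, the reversed path gives the same contradiction, using the weight associated with $P_j^{s'}$. Hence $P_j^{s'}=P_j^s$.

This covers all rigid $j$ except at most one, and that one follows from \eqref{e:circuit} in $X'$. So $s\mapsto P_j^s$ is locally constant along every coordinate line in $S$, and is therefore constant. Finally apply \eqref{e:shrink}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:cone}]
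All indices are rigid, so $u$ is affine on each flat. Flats differing in one line agree on a half-space, so the affine map is the same for all flats. After renumbering, $u=L\circ h+b$ with $\alpha'_i\circ L=c_i\alpha_i$ and $c_i>0$.

Suppose $x,y\in X_\omega$ have the same coordinate in $T_i$. We join them by a path on which $\alpha_i\circ h$ never exceeds its initial value. First move in a flat, parallel to $\ker\alpha_i$, to make the heights equal. For each $l\ne i$ there is $v$ with $\alpha_l(v)>0\ge\alpha_i(v)$. Going far enough in the direction $v$ and coming back along another $l$th line corrects the $l$th coordinate. By \eqref{e:path}, $F_i(x)=F_i(y)$. So $F_i$ factors through a map $f_i:T_i\to T_i'$.

For $x,y\in T_i$, apply \eqref{e:path} to the image of the path that goes up from $x$ and down to $y$. This gives $\mu(f_ix,f_iy)\le c_i\mu(x,y)+\alpha'_i(b)$. If the inequality were strict, $f_i$ would identify two distinct points of equal height lying above $x$ and $y$, and $F$ would not be injective. So equality holds, and $f_i$ multiplies distances by $c_i$. Pairs of points that differ only in $T_i$ show that $c_i\in[\kappa^{-1},\kappa]$.
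\end{proof}

\subsection{Rank one factors}

\begin{proposition}\label{p:prod}
Let $F:X_\omega\to X'_\omega$ be a bilipschitz bijection between cones of arbitrary model spaces. Then $p=p'$ and, after renumbering the rank one factors, $F$ is a product of bilipschitz bijections $(X_e)_\omega\to(X'_e)_\omega$, $0\le e\le p$.
\end{proposition}

\begin{proof}
Write $a=(a_0,t_1,\dots,t_p)$ according to \eqref{e:split}. By Step~II, $p=p'$. Let $U^e$ and $u^e$ denote the corresponding components of $U$ and $u$. By Corollary~\ref{c:affine}, for each $s\in S$ there is a permutation $\sigma_s$ of $\{1,\dots,p\}$ such that $U^e(a;s)=g_e^s(t_{\sigma_s(e)})$ on $\overline{\Delta_s}$ for $e\ge1$. The derivative of $g_e^s$ is nonzero almost everywhere.

\emph{The permutation is constant.} Use the notation for bridges, and suppose $\alpha_l$ is not a multiple of $t_{\sigma_s(e)}$. There are two points satisfying \eqref{e:facet} that differ only in $t_{\sigma_s(e)}$ and have different values of $U^e(\,\cdot\,;s)$. For small $|\tau|$ the values at the other ends of their bridges still differ. So $\sigma_{s^\tau}(e)=\sigma_s(e)$. At most one $e$ was excluded, so $\sigma_{s^\tau}=\sigma_s$. Thus $\sigma_s$ is constant on $S$, and we take it to be the identity.

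\emph{The function $g^s_e$ does not depend on $s_l$ unless $\alpha_l$ is a multiple of $t_e$.} Choose the vector $v$ of the bridge with $t_e(v)=0$. For $t\in t_e(\Delta_s)$ and $|\tau|<\tau_0$, with $\tau_0$ small, let $y(t,\tau)$ be $y+\tau v$ with its coordinate $t_e$ replaced by $t$. This point satisfies \eqref{e:facet} for $s^\tau$. By (U1), the function
\[
G(t,\tau)=g_e^{s^\tau}(t)=U^e\big(y(t,\tau);s^{-\tau_0}\big)
\]
is Lipschitz. For almost every $(t,\tau)$, $G$ is differentiable at $(t,\tau)$ and $U(\,\cdot\,;s^\tau)$ is differentiable at some $a\in\Delta_{s^\tau}$ with $t_e(a)=t$. Let $\alpha'_j$ be a weight of $X'_e$. At $a$, the form $dU_j$ is a positive multiple of a weight $\alpha_i$ of $X_e$.

Go straight from $(a,s^\tau)$ to $y(t,\tau)$, which leaves $U_j$ and $\alpha_i$ constant, and switch to $s^{-\tau_0}$. If $\partial_\tau G\ne0$, we can continue in a direction of the $(t,\tau)$-plane in which $\alpha_i$ increases and $U_j$ has negative derivative. This contradicts Corollary~\ref{c:support}. So $\partial_\tau G=0$ almost everywhere, as required.

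By \eqref{e:shrink}, $u^e\circ\xi$ is now a function of $t_e$ for each $e\geq1$. By Lemma~\ref{l:indep}, $u^0\circ\xi$ is a function of $a_0$. None of the functions of $t_e$ is constant on an interval, since otherwise $F\circ\xi$ would be constant on a segment by \eqref{e:path}. So the permutation is determined by the restriction of $u\circ\xi$ to any half-space, and is the same for all flats.

Two points with the same coordinate in $(X_e)_\omega$ are joined by finitely many segments in flats, along which this coordinate is fixed. Along them $u^e$ is constant. By \eqref{e:path}, so is the component of $F$ in $(X'_e)_\omega$.
\end{proof}

\subsection{A sublinear estimate}

We return from the cone by a compactness argument of the kind used by Kapovich, Kleiner and Leeb \cite{KKL}. Write $\phi_i=\pi'_i\circ\phi$ and $H_i=h\circ\phi_i$.

\begin{lemma}\label{l:sub}
Let $\phi$ be as in Theorem~\ref{t:main}. The weights of $X'$ can be renumbered so that the following holds. For each $\eps>0$ there is $C_\eps=C_\eps(\kappa,C,X,X')$ such that for all $x,y,i$, some $c\in[\kappa^{-1},\kappa]$ satisfies
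\begin{align*}
|d(\phi_ix,\phi_iy)-c\,d(\pi_ix,\pi_iy)|&\le\eps\,d(x,y)+C_\eps,\\
|H_i(x)-H_i(y)-c\,\alpha_i(h(x)-h(y))|&\le\eps\,d(x,y)+C_\eps.
\end{align*}
\end{lemma}

\begin{proof}
There is $R_\eps$, independent of $\phi$, such that on every ball $B(x_0,R)$ with $R\ge R_\eps$, both left sides are at most $\eps R$ for some numbering and some constants $c=c_i$. Otherwise the ultralimit of a sequence of counterexamples would contradict Theorem~\ref{t:cone}.

Take $\eps<1/(24\kappa)$ and $R_\eps$ large. For each $i$ there is a point $y$ that differs from $x_0$ only in $Z_i$ and has $R/8\le d(x_0,y)\le R/4$. The projections of $\phi x_0$ and $\phi y$ are more than $2\eps R$ apart in the factor numbered $i$. Now let $d(x_0,x_0')\le R/2$ and $R\le R'\le2R$. A numbering valid on $B(x_0',R')$ makes these projections at most $2\eps R$ apart in all factors but its own $i$th one. So the two numberings agree.

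Any two large balls are linked by a chain of such pairs, so a single numbering works for all balls and all small $\eps$. Apply the estimate with $x_0=x$ and $R=\max(R_\eps,d(x,y))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:prod}]
The equalities were proved above for the induced map of cones. The inequalities follow from Proposition~\ref{p:prod} by the argument of Lemma~\ref{l:sub}, with the nontrivial factors $X_e$ in place of the $Y_i$. They show that the map $\psi:X_e\to X'_e$ obtained by freezing the other coordinates is a quasi-isometric embedding with constants $O(1)$.

Let $w\in X'_e$ be at distance $R$ from the image of $\psi$. Choose $x$ in the frozen copy of $X_e$ with $d(\phi(x)_e,w)\le R+1$. Replace the $e$th coordinate of $\phi(x)$ by $w$, and choose $y$ with $\phi(y)$ within $C$ of the resulting point. Then $d(x,y)\le\kappa(R+1+2C)$. The point of the frozen copy with $e$th coordinate $y_e$ is within $d(x,y)$ of $y$. Hence
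\[
R\le d(\psi(y_e),w)\le C+\eps\kappa(R+1+2C)+C_\eps .
\]
Taking $\eps=1/(2\kappa)$ gives $R=O(1)$.
\end{proof}

\subsection{Completion of the proof of Theorem~\ref{t:main}}

Number the weights as in Lemma~\ref{l:sub}. Choose $v_i$ with $\alpha_i(v_i)=1$, put $M=\max_i\sum_l|\alpha_l(v_i)|\ge1$, and apply the lemma with $\eps=1/(8\kappa M)$.

\head{Boundary maps.} Fix $i$. For $x=(a,z)$ and $t\ge0$ put $x^t=(a-tv_i,z)$. The lemma gives
\[
H_i(x^t)\le H_i(x)-t/(2\kappa)+O(1).
\]
Write $\phi_i(x)=(\zeta(x),H_i(x))$. By \eqref{e:metric},
\[
\rho(\zeta(x),\zeta(y))\le\exp\big(H_i(x)+d(\phi_ix,\phi_iy)\big).
\]
So $\zeta(x^n)$ converges as $n\to\infty$, to a point within $O(e^{H_i(x)})$ of $\zeta(x)$.

Suppose $y$ has the same coordinate $z_i$ as $x$. Then $d(\pi_ix^t,\pi_iy^t)$ is constant and $d(x^t,y^t)\le2Mt+d(x,y)$. By the lemma, $d(\phi_ix^t,\phi_iy^t)-t/(4\kappa)$ is bounded above, so the two limits agree. This defines $f_i:Z_i\to Z'_i$. After moving $\phi$ by $O(1)$, which affects only the additive constants in the lemma, we have $\phi_i(x)=(f_i(z_i),H_i(x))$ for all $i$.

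\head{Heights.} Let $y$ be obtained from $x=(a,z)$ by replacing $z_i$ with a point $z'_i$ such that $e^{\alpha_i(a)}\le\rho(z_i,z'_i)\le\Lambda e^{\alpha_i(a)}$. We claim that
\begin{equation}\label{e:height}
\log\rho(f_iz_i,f_iz'_i)=H_i(x)+O(1).
\end{equation}
The upper bound holds because $d(x,y)=O(1)$. For the lower bound, note that $d(x^t,y^t)=d(\pi_ix^t,\pi_iy^t)=2t+O(1)$. So the lemma gives
\[
d(\phi_ix^t,\phi_iy^t)-|H_i(x^t)-H_i(y^t)|\ge t/\kappa-O(1).
\]
For some $t=O(1)$ this exceeds $2\log2$. Then \eqref{e:metric} forces $\log\rho(f_iz_i,f_iz'_i)\ge H_i(x^t)=H_i(x)+O(1)$, which proves the claim.

By \eqref{e:height}, $H_l(a,z)$ is determined up to $O(1)$ by $z_l$ and $\alpha_l(a)$. The forms $\alpha'_l$ with $l\ne i$ span $(A')^*$, so changing $z_i$ changes $h\circ\phi$ by $O(1)$. This holds for every $i$. Therefore
\[
h(\phi(a,z))=b+\Phi(a)+O(1),\qquad\alpha'_i(\Phi(a))=g_i(\alpha_i(a))+O(1),
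\]
for some $b\in A'$, some map $\Phi$, and locally bounded functions $g_i$ with $g_i(0)=0$.

\head{Linearity.} Fix $i$ and take $I$ as in \eqref{e:circuit}. By Theorem~\ref{t:cone}, applied to a cone limit of $\phi$, the form $\alpha'_i$ is a linear combination of the $\alpha'_l$, $l\in I$. Since $|I|\ge2$, there are vectors $v,v'$ with $\alpha_i(v)=\alpha_i(v')=1$ such that each $\alpha_l$, $l\in I$, vanishes on one of them. For $l\in I$ we then have
\[
g_l(\alpha_l(tv+t'v'))=g_l(\alpha_l(tv))+g_l(\alpha_l(t'v')).
\]
Taking the linear combination gives $g_i(t+t')=g_i(t)+g_i(t')+O(1)$.

Hence $\lim_n2^{-n}g_i(2^nt)$ exists, is additive, and is within $O(1)$ of $g_i(t)$. Being locally bounded, it equals $c_it$ for some $c_i$, and $c_i>0$ by the lemma. Thus $L(a)=\lim_n2^{-n}\Phi(2^na)$ is linear, $\alpha'_i\circ L=c_i\alpha_i$, and $\Phi=L+O(1)$. Now \eqref{e:height} reads $\rho(f_iz,f_iz')\asymp e^{\alpha'_i(b)}\rho(z,z')^{c_i}$. So $\phi$ is within $O(1)$ of a standard map.

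The image of $f_i$ is complete, hence closed. If $\phi$ is a quasi-isometry, every point $(z',t)\in Y'_i$ is within $O(1)$ of $f_i(Z_i)\times\R$. Letting $t\to-\infty$ shows that $z'\in f_i(Z_i)$. \qed

\section{Deduction of the rigidity results}

\subsection{Counting}

We exclude unimodular groups by comparing the size of a set with the size of its inverse. This is a form of the mass transport principle \cite{BLPS}. A counting argument with the same purpose in rank one appears in the appendix of \cite{DN}.

Let $X$ be a regular model space with a base point $o$ of height $0$. All cones are now taken at fixed base points, with scales $R_n=n$. On $X$, and likewise on $X_\omega$, define the \emph{descent}
\[
D(x,y)=\sum_i\delta_i\big(\mu(\pi_ix,\pi_iy)-h(\pi_iy)\big).
\]

Let $\cov(E,r)$ be the least number of sets of diameter at most $r$ that cover $E$. For nonempty sets $E_n$ within distance $O(n)$ of the base point, let $[E_n]$ be their limit in the cone, and put
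\[
\ent(E_n)=\lim_{\eps\to0}\ \lim_\omega\ \tfrac1n\log\cov(E_n,\eps n).
\]
If $[E_n]\subset[E'_n]$, then $E_n$ lies within $o(n)$ of $E'_n$ along $\omega$, so $\ent(E_n)\le\ent(E'_n)$. If maps $\phi_n$ induce a bilipschitz map of cones, then on $E_n$ they are bilipschitz up to an additive error $o(n)$ along $\omega$, so $\ent(\phi_nE_n)=\ent(E_n)$. In both statements the uniformity follows by choosing nearly worst points for each $n$.

Let $\G$ be a unimodular compactly generated locally compact group with a word metric. Let $f:\G\to X$ be a sublinear bilipschitz equivalence, with inverse equivalence $\bar f$. These induce mutually inverse bilipschitz maps of cones \cite{Co1}. For any sequence $\gamma_n$ of length $O(n)$, the maps $x\mapsto f(\gamma_n^{-1}\bar f(x))$ induce a bilipschitz bijection of $X_\omega$. Call such a bijection a \emph{$\G$-map}.

\begin{lemma}\label{l:count}
Suppose $X=W\times W'$, where $W$ is one of the factors in \eqref{e:split} and $W'$ is the product of the others. Suppose every $\G$-map is a product $F_W\times F_{W'}$ in which $F_W$ preserves the descent of $W_\omega$. Then $W$ is balanced.
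\end{lemma}

\begin{proof}
All sums below run over the weights of $W$. Fix a height $a$ of $W$, and put
\[
E_n=\{(na,z)\in W:\rho(z_i,o_i)\le1\text{ for all }i\}\times\{o_{W'}\}.
\]
By regularity and \eqref{e:metric}, $\ent(E_n)=\sum\delta_i\alpha_i(a)^-$, where $t^\pm=\max(\pm t,0)$. Also $D(x,o)=\tau$ for every $x\in[E_n]$, where $\tau=\sum\delta_i\alpha_i(a)^+$.

Let $\G_n=\bar f(E_n)V$, with $V$ a relatively compact open neighborhood of the identity. For fixed $\eps$ and large $n$, the Haar measure of $\G_n$ is at least a constant times $\cov(\bar f(E_n),\eps n)$. By unimodularity, $\G_n^{-1}$ has the same measure. Balls of radius $\eps n$ in $\G$ have measure at most $e^{O(\eps n)}$. So the sets $E'_n=f(\G_n^{-1})$ satisfy $\ent(E'_n)\ge\ent(E_n)$.

Take any $\gamma_n\in\G_n$, and let $F$ be the associated $\G$-map. It sends $x=[f(\gamma_n)]\in[E_n]$ to $o$, and $o$ to $y=[f(\gamma_n^{-1})]$. Hence $F_{W'}$ fixes $o_{W'}$, so $y\in W_\omega\times\{o_{W'}\}$, and $D(o,y)=D(x,o)=\tau$. After moving $E'_n$ by $o(n)$, we may thus assume that it lies in $W\times\{o_{W'}\}$ and that $D(o,\cdot)\le\tau n+o(n)$ on it.

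Partition $E'_n$ according to the values, up to error $1$, of $h(y)$ and of the numbers $\mu_i=\mu(\pi_io,\pi_iy)$. There are polynomially many pieces. In each piece $z_i$ lies in a ball of radius $O(e^{\mu_i})$. Cover that ball by sets of diameter $e^{\alpha_i(h(y))}$. This covers the piece by at most $e^{\tau n+o(n)}$ sets of bounded diameter. So $\ent(E'_n)\le\tau$.

We conclude that $\sum\delta_i\alpha_i(a)\ge0$ for every $a$. Therefore $\sum\delta_i\alpha_i=0$.
\end{proof}

\begin{theorem}\label{t:balanced}
If a regular model space $X$ is sublinearly bilipschitz equivalent to a unimodular compactly generated locally compact group, then $X_0$ is balanced.
\end{theorem}

\begin{proof}
Let $F$ be a $\G$-map. By Proposition~\ref{p:prod} it splits off a bijection $F_0$ of $(X_0)_\omega$. By Theorem~\ref{t:cone}, $F_0$ is given by bijections $T_i\to T_{\sigma(i)}$ that multiply distances and height differences by $c_i$.

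Consider the points of $X_\omega$ within distance $2$ of $o$ that differ from $o$ only in $T_i$. They form the limit of a sequence of sets with $\ent=\delta_i$. Their images are exactly the points within distance $2c_i$ of $F(o)$ that differ from it only in $T_{\sigma(i)}$. These form the limit of a sequence with $\ent=c_i\delta_{\sigma(i)}$. Since $F$ is induced by a sequence of maps, $\delta_i=c_i\delta_{\sigma(i)}$. So $F_0$ preserves $D$, and Lemma~\ref{l:count} applies.
\end{proof}

\subsection{Lie groups}

Theorem~\ref{t:sbe} is immediate from Theorem~\ref{t:balanced} and \S\ref{s:ex}. To handle rank one factors we quote the following known results.

\begin{theorem}\label{t:known}
Let $G$ and $G'$ be nondegenerate diagonal groups with $k=1$.
\begin{itemize}
\item[\rm(a)] If $G$ and $G'$ are quasi-isometric, then their lists of weights are proportional, up to order.
\item[\rm(b)] Suppose $G$ is not unimodular and its weights are not all equal. Then every $(\kappa,C)$-quasi-isometry of its model space to itself is within $O(1)$ of a standard map with $L=\mathrm{id}$ and no renumbering.
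\end{itemize}
\end{theorem}

For weights of one sign, (a) is in \cite{Xie} and (b) is the main result of \cite{SX}. For non-unimodular groups with weights of both signs, (a) is in \cite{Fe}, and (b) is \cite[Theorem 4.1]{Fe} together with the computation of the height map in \cite[\S2.3]{DN}. For unimodular groups, (a) is in \cite{Pe}. These three classes are distinguished from one another by hyperbolicity and by the existence of metric F\"olner sets.

\begin{proof}[Proof of Theorem~\ref{t:lie}]
Let $f:\G\to X$ be a quasi-isometry from a finitely generated group to the model space of $G$. By Theorem~\ref{t:balanced}, $G_0$ is unimodular.

The maps $\phi_\gamma(x)=f(\gamma\bar f(x))$ are quasi-isometries with uniform constants. Theorem~\ref{t:prod} attaches to each a permutation of the rank one factors. This permutation can be read from the induced map of $X_\omega$, so it depends homomorphically on $\gamma$. After passing to a subgroup of finite index, we may assume it is always trivial.

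By the uniformity in Theorem~\ref{t:prod}, every $\G$-map is now a product whose $e$th factor is a limit of quasi-isometries of $X_e$ with uniform constants. Suppose some $G_e$, $e\ge1$, satisfies the hypothesis of Theorem~\ref{t:known}(b). Then these quasi-isometries preserve $D$ up to $O(1)$, so their limit preserves $D$. By Lemma~\ref{l:count}, $G_e$ is unimodular, a contradiction. Hence each $G_e$ is unimodular or has all its weights equal.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:lieclass}]
Let $G$ and $G'$ be quasi-isometric. By Theorem~\ref{t:prod} and Theorem~\ref{t:known}(a), we may assume that they have no rank one factors. Theorem~\ref{t:main} gives a bijective standard map. Comparing dimensions of boundaries gives $\delta'_i=\delta_i/c_i$.

The map $(z,t)\mapsto(f_iz,c_it+\alpha'_i(b))$ is a quasi-isometry $Y_i\to Y'_i$. These spaces are the models of rank one groups with weights $(\nu_l)$ and $(\nu'_l)$, in the notation of \S\ref{s:ex}. By Theorem~\ref{t:known}(a) the two lists are proportional. Their sums are $\delta_i$ and $\delta'_i$, so $\nu'_l=\nu_l/c_i$ after reordering. Hence $\lambda'_l\circ L=\nu'_lc_i\alpha_i=\lambda_l$ for every $l$, and $G\cong G'$. The converse is clear.
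\end{proof}

\subsection{Graphs}

\begin{proof}[Proof of Theorem~\ref{t:dlclass}]
Grouping the levels of the trees in blocks of $r$ gives a bijective standard map between the models of $\DL(q_1,\dots,q_N)$ and $\DL(q_1^r,\dots,q_N^r)$. So the condition is sufficient.

Conversely, a quasi-isometry forces $N=N'$ by Theorem~\ref{t:prod}. The case $N=2$ is proved in \cite{EFW1,EFW2}, so let $N\ge3$ and apply Theorem~\ref{t:main}. The only linear relation among the weights is $\sum\alpha_i=0$, so all the $c_i$ have a common value $c$. Comparing dimensions gives $\log q_i=c\log q'_i$.

Thus $f_i$ is a bilipschitz bijection from $(Z_i,\rho^{\log q_i})$ to $(Z'_i,\rho^{\log q'_i})$. These are the $q_i$-adic and $q'_i$-adic numbers with their usual metrics. Cooper \cite{Coo} showed that such a bijection exists only if $q_i$ and $q'_i$ are powers of a common integer. Hence $c=s/r$ is rational, and $q_i^r=(q'_i)^s$ for all $i$.
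\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:dl}]
Suppose the $q_i$ are not all equal. For $N\ge3$ we have $X=X_0$, which is not balanced, so Theorem~\ref{t:balanced} applies. For $N=2$ the statement is proved in \cite{EFW1}.

For the converse, $\DL(q,\dots,q)$ is a Cayley graph when every prime power in the factorization of $q$ is large enough in terms of $N$ \cite{BNW}. By Theorem~\ref{t:dlclass} we may replace $q$ by a power for which this holds.
\end{proof}

\end{document}
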